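\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\V}{\mathbb V}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
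\newcommand{\la}{\lambda}

\begin{document}

\title{Current algebras and Poisson traces on affine Grassmannian slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the 0th Poisson homology of the transversal slices in a type ADE affine Grassmannian with the multiplicity spaces of local Weyl modules for the current algebra. This proves Proudfoot's conjecture for all such slices, and the Etingof--Schedler conjecture for their minuscule resolutions. We also bound the Poisson homology of any conical symplectic resolution with isolated torus fixed points in terms of its fixed point scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Traces which are hard to compute one at a time can become accessible when they are assembled into a representation. Beliakova, Habiro, Lauda and Webster \cite{BHLW}, and independently Shan, Varagnolo and Vasserot \cite{SVV}, showed this for the cyclotomic KLR algebras of a Lie algebra $\g$ of type ADE. Their traces are the weight spaces of the local Weyl module $W(\la)$ for the current algebra $\g[t]$. The Weyl module bounds the trace from above, and a separate count shows that the bound is attained.

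We apply this idea to another kind of trace. The {\bf 0th Poisson homology} of an affine Poisson variety $X$ is
\[
\HP_0(X)=\C[X]/\{\C[X],\C[X]\}.
\]
Its dual is the space of Poisson traces, and its dimension bounds the number of finite dimensional simple modules of any quantization of $X$. Two conjectures predict its value.

The first is due to Etingof and Schedler \cite{ES3,ES4}. They attach to $X$ a $D$-module $M(X)$ whose direct image to a point has $\HP_0(X)$ in degree zero \cite{ES1}. For a symplectic resolution $\pi\colon\tilde X\to X$, they conjecture that
\begin{equation}\label{eq:ES}
M(X)\cong\pi_+\omega_{\tilde X},\qquad\text{and in particular}\qquad \HP_0(X)\cong H^{\dim X}(\tilde X).
\end{equation}
The second is due to Proudfoot \cite{Pr}. It says that for a pair of symplectic dual cones, the graded space $\HP_0$ of one is the intersection cohomology of the other.

The conjecture \eqref{eq:ES} is known for Slodowy slices in the full nilpotent cone \cite{ES2}, for symmetric powers of Kleinian singularities \cite{ES3} and for hypertoric varieties \cite{PS}. The gradings in these cases are described in \cite{BS,ES3,Pr}. To our knowledge, both conjectures have remained open for the basic example of symplectic duality, in which the slice $X^\la_\mu$ between two Schubert varieties of the affine Grassmannian is paired with the affine quiver variety $\fM_0(\la,\mu)$. We grade $\C[X^\la_\mu]$ by loop rotation, and write $V(\mu)$ for the simple $\g$-module of highest weight $\mu$.

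\begin{itheorem}\label{thm:A}
Let $\g$ be of type ADE and let $\mu\le\la$ be dominant weights. For every $d$,
\[
\dim \HP_0(X^\la_\mu)_d=\dim \IH^{2d}(\fM_0(\la,\mu)),
\]
and this number is the multiplicity of $V(\mu)$ in the part of $W(\la)$ of degree $\frac12(|\la|^2-|\mu|^2)-d$.
\end{itheorem}

The odd intersection cohomology vanishes, so this is Proudfoot's conjecture for all of these slices. By \cite[Theorem A]{BHLW}, it also matches Poisson traces on $X^\la_\mu$ with highest weight vectors in the trace of the cyclotomic KLR algebra. In fact we determine the entire $D$-module.

\begin{itheorem}\label{thm:B}
Under the same assumptions,
\[
M(X^\la_\mu)\cong\bigoplus_{\mu\le\nu\le\la}\IC(X^\nu_\mu)\otimes\HP_0(X^\la_\nu).
\]
If $\la$ is a sum of minuscule weights, then \eqref{eq:ES} holds for the convolution resolution of $X^\la_\mu$.
\end{itheorem}

In type A the last hypothesis always holds, and the slices are the intersections of nilpotent orbit closures with Slodowy slices \cite{WWY}. So Theorem \ref{thm:B} covers the cotangent bundles of all partial flag varieties of type A and their Slodowy varieties. The case known before is that of the full flag variety.

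For the proof, we glue the modules $M(X^\la_\mu)$ for all $\mu$ into one $D$-module on a Schubert variety. This is an affine analogue of the use of the Hotta--Kashiwara module in \cite{ES2}. Poisson traces then become invariant vectors in representations of the affine Lie algebra at the critical level. Multiplication by sections of the basic line bundle lowers the level by one, and embeds these vectors in a Weyl module. A character count for $\la\to\infty$, based on theorems of Feigin--Frenkel and Beilinson--Drinfeld, shows that nothing is missed. The same sections appear in Zhu's description of the torus fixed subschemes of Schubert varieties \cite{Zhu}, and the shift of level by one is familiar from the coset construction of $W$-algebras \cite{ACL}.

The conjecture \eqref{eq:ES} cannot hold without some hypothesis. A point leaf forces $\HP_0\neq0$, while the central fiber of a resolution can have less than half the dimension; see \cite{Ts}. Our last result gives a sufficient condition, in any type. It compares a special fiber with a generic one, as is done for global Weyl modules in \cite{BHLW}.

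\begin{itheorem}\label{thm:C}
Let $\pi\colon\tilde X\to X$ be a conical symplectic resolution, with a Hamiltonian action of $T=\C^\times$ which commutes with the scaling and has finitely many fixed points on $\tilde X$. Let $X^T$ be the fixed subscheme. Then
\[
0\le \dim\HP_0(X)-\dim H^{\dim X}(\tilde X)\le \dim\C[X^T]-|\tilde X^T|.
\]
\end{itheorem}

The first inequality is known \cite{ES4}. The vanishing of the right side is a consequence of the Hikita--Nakajima conjecture; see Remark \ref{rem:Hikita}. A relation between traces and $\C[X^T]$ also underlies \cite{KMP}.

Sections \ref{sec:trace} and \ref{sec:weyl} collect facts about Poisson traces and Weyl modules. In Section \ref{sec:slices} we construct the $D$-module on the affine Grassmannian. Section \ref{sec:inj} embeds Poisson traces in the Weyl module, and Section \ref{sec:surj} finds the image. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:results}. Theorem \ref{thm:C} is proved in Section \ref{sec:fixed}, which uses only Section \ref{sec:trace}.

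\section{The Poisson trace}\label{sec:trace}

\subsection{$D$-modules defined by vector fields}
We work over $\C$ and use right $D$-modules. A $D$-module $\cF$ on a singular variety $Y$ is defined by local embeddings in smooth varieties. We write $\cF_Y$ for its subsheaf killed by the ideal $I_Y$. This is an $\cO_Y$-module, on which vector fields on $Y$ act from the right.

Let $Y$ be normal, and let $\omega_Y$ be the direct image of the canonical bundle of its smooth locus. A vector field $\xi$ acts on $\omega_Y$ by $s\xi=-\mathrm{Lie}_\xi s$. For a set $\mathcal A$ of vector fields, let $M(Y,\mathcal A)$ be the quotient of the induced module $\omega_Y\otimes D$ characterized by
\begin{equation}\label{eq:univ}
\Hom(M(Y,\mathcal A),\cF)=\{\phi\in\Hom_{\cO_Y}(\omega_Y,\cF_Y)\mid \phi(s\xi)=\phi(s)\xi\text{ for }\xi\in\mathcal A\}.
\end{equation}
Since $s(f\xi)=(sf)\xi$, it depends only on the $\cO_Y$-module generated by $\mathcal A$. If $\omega_Y$ has a generator killed by $\mathcal A$, then
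\begin{equation}\label{eq:cyclic}
M(Y,\mathcal A)=D/(I_YD+\mathcal AD).
\end{equation}

\subsection{The Poisson $D$-module}
Let $X$ be a normal affine Poisson variety which is symplectic away from codimension two. The Liouville form generates $\omega_X$ and is killed by the Hamiltonian vector fields $\xi_f$. The module $M(X)$ of \cite{ES1} is \eqref{eq:cyclic} for $\mathcal A=\{\xi_f\mid f\in\C[X]\}$.

Suppose that $X$ is conical with vertex $0$, and let $\delta$ be the delta module at $0$. Then $\delta_X$ is the graded dual of $\C[X]$, so
\begin{equation}\label{eq:HP}
\Hom(M(X),\delta)=\HP_0(X)^*.
\end{equation}
Here and below, duals of graded spaces are graded duals.

\section{Weyl modules and the affine Grassmannian}\label{sec:weyl}

\subsection{Schubert varieties}
Let $\g$ be simple of type ADE, with rank $r$, Coxeter number $h$, Weyl group $\mathsf W$, sign character $\varepsilon$ and Weyl vector $\rho$. Normalize the invariant form so that roots have square length $2$. It identifies the weight lattice with the coweight lattice, and
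\begin{equation}\label{eq:h}
\sum_{\alpha>0}(\alpha,\nu)\alpha=h\nu .
\end{equation}
Write $\chi_\mu$ for the character of $V(\mu)$, and put $\la^*=-w_0\la$. The {\bf local Weyl module} $W(\la)$ is the universal finite dimensional graded $\g[t]$-module generated in degree $0$ by a vector of weight $\la$ which is killed by $\mathfrak n^+[t]\oplus t\mathfrak h[t]$.

Let $G$ be the simply connected group of $\g$, and $K=G[[t]]$. Let $\Gr$ be one connected component of the affine Grassmannian of the adjoint group. The weights labeling points of $\Gr$ all lie in the corresponding coset of the root lattice. For dominant $\la$, let $\Gr^\la=Kt^\la$, with closure $Y_\la$. The variety $Y_\la$ is normal, and $Y_\la\setminus\Gr^\la$ has codimension at least two. As an ind-scheme, $\Gr$ is the union of the $Y_\la$ \cite{BD,Ku}.

We grade by loop rotation, so that $\g\otimes t^n$ raises degree by $n$, and record the degree by a variable $q$. The tangent space at $t^\nu$ has the weights
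\[
\Psi_\nu=\{\alpha+n\delta\mid n<(\alpha,\nu)\},\qquad e^{\alpha+n\delta}=q^ne^\alpha,
\]
where $\alpha$ runs over the weights of $\g$ with multiplicity. Let $\cL$ be the ample generator of the Picard group. It is $K$-equivariant, and we normalize the grading so that its fiber at $t^\nu$ has character $e^\nu q^{|\nu|^2/2}$.

\begin{lem}\label{lem:omega}
There is a $K$-equivariant isomorphism $\omega_{Y_\la}\cong\cL^{-h}|_{Y_\la}$, homogeneous up to a shift.
\end{lem}

\begin{proof}
An equivariant line bundle on $\Gr^\la$ is determined by its weight at $t^\la$. For the canonical bundle this weight is $-h\la$, by \eqref{eq:h}. The resulting isomorphism is unique up to a scalar, hence homogeneous. It extends to $Y_\la$ by normality.
\end{proof}

\subsection{Weyl modules}
Put $E(\la)=\Gamma(Y_\la,\cL)$. We use three known facts.
\begin{enumerate}
\item[(W1)] The bundle $\cL$ is globally generated. For $\la\le\la'$ the restriction $E(\la')\to E(\la)$ is onto, and its kernel generates $I\otimes\cL$, where $I$ is the ideal of $Y_\la$ in $Y_{\la'}$. See \cite[Chapter 8]{Ku} and, for the last statement, the standard monomial theory of \cite{Li}.
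\item[(W2)] The union of the Demazure modules $E(\la)^*$ is an integrable module of level one \cite{Ku}. Its graded dual $E$ has character $\sum_\nu e^\nu q^{|\nu|^2/2}/(q)_\infty^r$, where $(q)_\infty=\prod_{n\ge1}(1-q^n)$ \cite{FK}.
\item[(W3)] We have $E(\la)^*\cong W(\la^*)$, with generator in degree $-|\la|^2/2$. If $\la=\sum\la_i$ with all $\la_i$ minuscule, then $E(\la)\cong\bigotimes V(\la_i)$ as a $\g$-module \cite{FL}.
\end{enumerate}
Write $[N:V(\mu)]_q$ for the graded multiplicity. Applying the diagram automorphism $-w_0$ to (W3) gives
\begin{equation}\label{eq:EW}
[E(\la):V(\mu)]_q=q^{|\la|^2/2}\,[W(\la):V(\mu)]_{q^{-1}}.
\end{equation}

\begin{lem}\label{lem:mult}
For dominant $\mu\le\la$,
\begin{align}
[E:V(\mu)]_q&=q^{|\mu|^2/2}\,(q)_\infty^{-r}\prod_{\alpha>0}(1-q^{(\mu+\rho,\alpha)}),\label{eq:multE}\\
[E(\la):V(\mu)]_q&=q^{|\mu|^2/2}\sum_d\dim\IH^{2d}(\fM_0(\la,\mu))\,q^d.\label{eq:multIH}
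\end{align}
\end{lem}

\begin{proof}
By (W2), the first multiplicity is $(q)_\infty^{-r}\sum_w\varepsilon(w)q^{|\mu+\rho-w\rho|^2/2}$. The Weyl denominator formula turns this into \eqref{eq:multE}.

Let $\fM(\la,\mu)$ be the smooth quiver variety, of dimension $|\la|^2-|\mu|^2$. Its odd cohomology vanishes. By \cite{KN} and \eqref{eq:EW}, the $\mu$ weight space of $E(\la)$ has dimension $\dim H^{2d}(\fM(\la,\mu))$ in degree $|\mu|^2/2+d$. Nakajima's form of the decomposition theorem \cite[\S15]{Na} gives
\[
H^{j}(\fM(\la,\mu))\cong\bigoplus_{\mu\le\nu\le\la}V(\nu)_\mu\otimes\IH^{j-|\nu|^2+|\mu|^2}(\fM_0(\la,\nu)),
\]
with $\nu$ dominant. The matrix $(\dim V(\nu)_\mu)$ is unitriangular, so \eqref{eq:multIH} follows, as does the vanishing of odd $\IH$.
\end{proof}

\section{A $D$-module on the affine Grassmannian}\label{sec:slices}

\subsection{Transversal slices}
Put $\fd=\g((t^{-1}))$, $\fd_+=\g[t]$ and $\fd_-=t^{-1}\g[[t^{-1}]]$. The residue pairing makes these a Manin triple. Let $G_-$ be the pro-unipotent group with Lie algebra $\fd_-$, and let $\cW_\mu=G_-t^\mu$ be its orbit in the thick Grassmannian. For dominant $\mu\le\la$, the slice is
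\[
X^\la_\mu=\cW_\mu\cap Y_\la .
\]
By \cite[\S2]{KWWY}, it is an affine Poisson variety, conical for loop rotation with vertex $t^\mu$. Its symplectic leaves are the $\cW_\mu\cap\Gr^\nu$ with $\mu\le\nu\le\la$.

The Poisson structure is the one given by the Manin triple; see also \cite{LY}. For a function $f$ on $\cW_\mu$ and a point $x$, define $p_f(x)\in\fd_+$ by
\[
(p_f(x),y)=(y\cdot f)(x)\qquad\text{for all } y\in\fd_-.
\]
Up to a fixed nonzero constant, $\xi_f(x)$ is the tangent vector at $x$ generated by $p_f(x)$.

Let $U\subset K$ be the unipotent group with Lie algebra
\[
\mathfrak u=\bigoplus_{\alpha>0}\ \bigoplus_{0\le n<(\alpha,\mu)}\g_\alpha t^n .
\]
The group $t^\mu G_-t^{-\mu}$ is the product of $U$ and its own intersection with $G_-$. So the action identifies $U\times\cW_\mu$ with an open cell around $t^\mu$. Since $Y_\la$ is stable under $U$, it identifies $U\times X^\la_\mu$ with an open subset of $Y_\la$.

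\subsection{The module $\cM_\la$}
Choose $N$ such that $t^N\g[t]$ acts trivially on $Y_\la$, and put $\mathfrak k=\g[t]/t^N\g[t]$. Define
\[
\cM_\la=M(Y_\la,\mathfrak k).
\]
It is a coherent, strongly $K$-equivariant $D$-module, and it is weakly equivariant for loop rotation. The category of such $K$-equivariant modules is semisimple, with simple objects $\IC_\nu=\IC(Y_\nu)$ \cite{Lu,MV}. Hence
\begin{equation}\label{eq:semisimple}
\cM_\la\cong\bigoplus_{\nu\le\la}\IC_\nu\otimes\Hom(\cM_\la,\IC_\nu)^* .
\end{equation}

\begin{prop}\label{prop:restrict}
The restriction of $\cM_\la$ to $U\times X^\la_\mu$ is $\omega_U\boxtimes M(X^\la_\mu)$. Consequently there is an isomorphism
\[
\HP_0(X^\la_\mu)^*\cong\Hom(\cM_\la,\IC_\mu),
\]
which is homogeneous up to a shift.
\end{prop}

\begin{proof}
Write $X=X^\la_\mu$. For $x\in X$, let $\mathfrak l_x\subset\fd$ be the stabilizer of $x$. It is conjugate to $\fd_+$, so it is Lagrangian. As $f$ varies, $p_f(x)$ runs over the annihilator in $\fd_+$ of $\fd_-\cap\mathfrak l_x$. This annihilator is
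\[
\mathfrak e_x=\fd_+\cap(\fd_-+\mathfrak l_x).
\]
The product decomposition of the open cell shows that $\mathfrak u$ is a complement to $\fd_-+\mathfrak l_x$ in $\fd$. Therefore $\fd_+=\mathfrak u\oplus\mathfrak e_x$.

By Nakayama's lemma, $\cO_{U\times X}\otimes\mathfrak k$ is thus generated by $\mathfrak u$ and the sections $(u,x)\mapsto\operatorname{Ad}_up_f(x)$. The vector fields of the former span the tangent bundle of $U$. Those of the latter are the fields $(0,\xi_f)$, up to the fixed constant. So on $U\times X$ we may replace $\mathfrak k$ by these two families in \eqref{eq:univ}.

The product of an invariant volume form on $U$ with the Liouville form on $X$ generates $\omega_{U\times X}$, and is killed by both families. Now \eqref{eq:cyclic} gives the first claim.

The module $\IC_\nu$ restricts to $\omega_U\boxtimes\IC(X^\nu_\mu)$ if $\nu\ge\mu$, and to zero otherwise. As $X^\mu_\mu$ is a point, the second claim follows from \eqref{eq:semisimple} and \eqref{eq:HP}. The product decomposition and the volume form are homogeneous, hence so is the isomorphism.
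\end{proof}

\section{Injectivity results}\label{sec:inj}

\subsection{Induced modules}
Let $\hat\g$ be the affine Lie algebra, and $\hat\g_\pm=t^{\pm1}\g[t^{\pm1}]$. For a $\g$-module $N$, let $\V_\kappa(N)=U(\hat\g_-)\otimes N$ be the induced module of level $\kappa-h$. The critical level is $\kappa=0$. Let $\pr\colon\V_\kappa(N)\to N$ be the projection to the top degree.

The next lemma is an instance of Jantzen's determinant method \cite{Ja}. We include a proof.

\begin{lem}\label{lem:simple}
Let $\mu$ be dominant. Every $\g[t]$-submodule of $\V_{-1}(V(\mu))$ on which $\pr$ vanishes is zero. In particular $\V_{-1}(V(\mu))$ is simple.
\end{lem}

\begin{proof}
For $N$ in category $\cO$, consider
\[
S_N\colon\V_\kappa(N)\to U(\hat\g_+)^*\otimes N,\qquad v\mapsto\big(u\mapsto\pr(uv)\big).
\]
We must show that $S_{V(\mu)}$ is injective at $\kappa=-1$. Fix a weight preserving identification of $U(\hat\g_+)^*$ with $U(\hat\g_-)$. Then $S_N$ is an endomorphism of $U(\hat\g_-)\otimes N$, natural in $N$ and polynomial in $\kappa$. Its determinant on each affine weight space is multiplicative in short exact sequences.

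Let $N$ be the Verma module of highest weight $\gamma$. Composing $S_N$ with the Shapovalov map of $N$ gives the Shapovalov map of the affine Verma module. So $\det S_N$ is the product of those factors in the Kac--Kazhdan formula \cite{KK} which do not belong to roots of $\g$. Apart from a nonzero constant and a power of $\kappa$, these factors are
\[
(\gamma+\rho,\alpha)+m\kappa-n,\qquad \alpha\text{ a root of }\g,\quad m,n\ge1.
\]
The exponents of such a factor on the various weight spaces have generating function $e^{\gamma-n\alpha}q^{-mn}/\mathsf D$, where $\mathsf D$ is the affine Weyl denominator.

By the Weyl character formula, the orders of vanishing of $\det S_{V(\mu)}$ at $\kappa=-1$ therefore have generating function
\[
\frac{e^{-\rho}}{\mathsf D}\sum \varepsilon(w)\,e^{w(\mu+\rho)-n\alpha}\,q^{-mn}.
\]
The sum is over all $(w,\alpha,m,n)$ with $(w(\mu+\rho),\alpha)=m+n$. The involution
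\[
(w,\alpha,m,n)\mapsto(s_\alpha w,-\alpha,n,m)
\]
preserves this condition and the monomial, and reverses the sign. So the sum is zero.
\end{proof}

\subsection{Global sections}
For a $D$-module $\cF$ on $\Gr$, put
\[
\Gamma_k(\cF)=\varinjlim_\la\Gamma(Y_\la,\cF_{Y_\la}\otimes\cL^k).
\]
This is a $\hat\g$-module of level $-k$. The functor $\Gamma_k$ is exact for $k\ge h$, that is, at the critical level and below \cite[Theorems 1.1, 1.2]{FG}. Write
\[
\mathsf Z=\prod_{\beta\in\Psi_0}(1-e^\beta)^{-1}
\]
for the character of $U(\hat\g_-)$.

\begin{lem}\label{lem:char}
Put $c_\mu=|\mu|^2/2+(\mu,\rho)$. Then
\[
\ch\Gamma_h(\IC_\mu)=\chi_\mu(q^\rho)\,\mathsf Z,\qquad \ch\Gamma_{h+1}(\IC_\mu)=q^{c_\mu}\chi_\mu\,\mathsf Z .
\]
\end{lem}

\begin{proof}
Let $j_\nu\colon C_\nu\to\Gr$ be the Iwahori orbit of $t^\nu$, and put $m(\nu)=\dim V(\mu)_\nu$. The stalk of $\IC_\mu$ at $t^\nu$ has Euler characteristic $(-1)^{(2\rho,\mu)}m(\nu)$ \cite{Lu}. So in the Grothendieck group of modules equivariant for the Iwahori subgroup and loop rotation,
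\[
[\IC_\mu]=\sum_\nu(-1)^{(2\rho,\mu)+\dim C_\nu}\,m(\nu)\,[j_{\nu+}\omega_{C_\nu}].
\]

The orbit $C_\nu$ is an affine space. Its tangent weights are the positive affine roots in $\Psi_\nu$, and its normal weights are the negative ones. Each tangent weight $\beta$ contributes $e^{-\beta}/(1-e^{-\beta})$ to the character of the sections of $j_{\nu+}\omega_{C_\nu}$, and each normal weight contributes $1/(1-e^\beta)$. Thus
\[
\ch\Gamma_k(j_{\nu+}\omega_{C_\nu})=(-1)^{\dim C_\nu}e^{k\nu}q^{k|\nu|^2/2}\prod_{\beta\in\Psi_\nu}(1-e^\beta)^{-1},
\]
expanded in negative affine roots.

We compare the last product with $\mathsf Z$. For $\alpha>0$ and $a=(\alpha,\nu)$, the roots $\pm\alpha+n\delta$ contribute to their ratio the factor
\[
(-1)^a\,e^{-a\alpha}\,q^{-a(a+1)/2}\,\frac{1-q^ae^\alpha}{1-e^\alpha},
\]
for either sign of $a$. Multiply over $\alpha$, and use \eqref{eq:h}, the denominator formula and $(2\rho,\nu)\equiv(2\rho,\mu)\bmod 2$. By exactness of $\Gamma_k$ we obtain
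\begin{equation}\label{eq:chark}
\ch\Gamma_k(\IC_\mu)=\mathsf Z\cdot
\frac{\sum_{\nu,w}m(\nu)\,\varepsilon(w)\,e^{(k-h)\nu+w\rho}\,q^{(k-h)|\nu|^2/2+(w\rho,\nu)}}{\sum_w\varepsilon(w)e^{w\rho}}.
\end{equation}

For $k=h$, the sum $\sum_\nu m(\nu)q^{(w\rho,\nu)}$ equals $\chi_\mu(q^\rho)$ for every $w$. This gives the first formula.

For $k=h+1$, the numerator is the image of
\[
\sum_{\nu,w}m(\nu)\varepsilon(w)e^{\nu+w\rho}=\sum_w\varepsilon(w)e^{w(\mu+\rho)}
\]
under the linear map $e^\gamma\mapsto q^{(|\gamma|^2-|\rho|^2)/2}e^\gamma$. This map multiplies every term on the right by $q^{c_\mu}$, which gives the second formula.
\end{proof}

\begin{prop}\label{prop:weyl}
We have $\Gamma_{h+1}(\IC_\mu)\cong\V_{-1}(V(\mu))$, with top degree $c_\mu$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:char}, the top degree part is $V(\mu)$. It is killed by $\hat\g_+$, so there is a nonzero map from $\V_{-1}(V(\mu))$. This map is injective by Lemma \ref{lem:simple}, and the two characters agree.
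\end{proof}

\subsection{A map to the Weyl module}
Put
\[
S_\mu=\Gamma_h(\IC_\mu)^{\g[[t]]}.
\]
For $\la\ge\mu$, let $S^\la_\mu\subset S_\mu$ consist of the sections killed by the ideal of $Y_\la$. These subspaces exhaust $S_\mu$. By \eqref{eq:univ} and Lemma \ref{lem:omega},
\begin{equation}\label{eq:S}
\Hom(\cM_\la,\IC_\mu)\cong S^\la_\mu,
\end{equation}
homogeneously up to a shift.

For $s\in S^\la_\mu$, multiplication $\sigma\mapsto\sigma s$ is a map of $\g[t]$-modules $E(\la)\to\Gamma_{h+1}(\IC_\mu)$. Using Proposition \ref{prop:weyl}, define
\[
\Phi_\la\colon S^\la_\mu\to\Hom_\g(E(\la),V(\mu)),\qquad \Phi_\la(s)(\sigma)=\pr(\sigma s).
\]
It preserves degrees if $V(\mu)$ is placed in degree $c_\mu$, and it is compatible with increasing $\la$.

\begin{prop}\label{prop:inj}
The map $\Phi_\la$ is injective.
\end{prop}

\begin{proof}
If $\Phi_\la(s)=0$, then $\pr$ vanishes on the $\g[t]$-submodule $E(\la)s$. This submodule is zero by Lemma \ref{lem:simple}. Since $\cL$ is globally generated, $s=0$.
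\end{proof}

\section{Surjectivity results}\label{sec:surj}

We first treat the limit of all $\la$. Let $\V=\V_0(\C)$ be the vacuum module at the critical level, and let $\mathfrak z=\V^{\g[[t]]}$ be its endomorphism ring. We need two theorems.
\begin{enumerate}
\item[(C1)] (Feigin--Frenkel; see \cite{Fr}.) The ring $\mathfrak z$ is polynomial, with one generator of degree $-n$ for each exponent $e_i$ of $\g$ and each integer $n>e_i$.
\item[(C2)] (Beilinson--Drinfeld \cite{BD}; see also \cite{Ra}.) The $\hat\g$-module $\Gamma_h(\IC_\mu)$ is a finite direct sum of copies of $\V$.
\end{enumerate}

\begin{prop}\label{prop:limit}
The limit $\Phi\colon S_\mu\to\varinjlim_\la\Hom_\g(E(\la),V(\mu))$ of the maps $\Phi_\la$ is an isomorphism.
\end{prop}

\begin{proof}
By (C2), $S_\mu$ is a graded free $\mathfrak z$-module of finite rank, and the natural map $\V\otimes_{\mathfrak z}S_\mu\to\Gamma_h(\IC_\mu)$ is an isomorphism. Lemma \ref{lem:char} then gives $\ch S_\mu=\chi_\mu(q^\rho)\ch\mathfrak z$.

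Put $p=q^{-1}$. The number of positive roots of height $n$ is the number of exponents $e_i\ge n$. So (C1) and the Weyl character formula give
\[
\ch\mathfrak z=(p)_\infty^{-r}\prod_{\alpha>0}(1-p^{(\rho,\alpha)}),\qquad
\chi_\mu(q^\rho)=q^{(\mu,\rho)}\prod_{\alpha>0}\frac{1-p^{(\mu+\rho,\alpha)}}{1-p^{(\rho,\alpha)}}.
\]
Hence
\[
\ch S_\mu=q^{(\mu,\rho)}(p)_\infty^{-r}\prod_{\alpha>0}(1-p^{(\mu+\rho,\alpha)}).
\]
The target of $\Phi$ has character $q^{c_\mu}[E:V(\mu)]_{p}$. By \eqref{eq:multE}, this is the same series. Since $\Phi$ is injective and the graded pieces are finite dimensional, $\Phi$ is bijective.
\end{proof}

\begin{thm}\label{thm:iso}
For all dominant $\mu\le\la$, the map $\Phi_\la$ is an isomorphism.
\end{thm}

\begin{proof}
Let $\phi\in\Hom_\g(E(\la),V(\mu))$. By Proposition \ref{prop:limit}, there are $\la'\ge\la$ and $s\in S^{\la'}_\mu$ such that $\Phi_{\la'}(s)$ is the pullback of $\phi$. Let $J$ be the kernel of $E(\la')\to E(\la)$. Then $Js$ is a $\g[t]$-submodule on which $\pr$ vanishes, so $Js=0$ by Lemma \ref{lem:simple}.

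By (W1), $J$ generates the ideal of $Y_\la$ in $Y_{\la'}$, twisted by $\cL$. Thus $s\in S^\la_\mu$, and $\Phi_\la(s)=\phi$.
\end{proof}

\section{Poisson trace results}\label{sec:results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Combining Proposition \ref{prop:restrict}, \eqref{eq:S} and Theorem \ref{thm:iso}, and dualizing, we get
\begin{equation}\label{eq:main}
\HP_0(X^\la_\mu)\cong\Hom_\g(V(\mu),E(\la)),
\end{equation}
homogeneously up to a shift. It remains to find the shift.

The point $t^\mu$ is a leaf, so evaluation there is a Poisson trace. Hence the lowest degree on the left is $0$. By \eqref{eq:multIH}, the lowest degree on the right is $|\mu|^2/2$. The Hilbert series of $\HP_0(X^\la_\mu)$ is therefore $q^{-|\mu|^2/2}[E(\la):V(\mu)]_q$. Now apply \eqref{eq:multIH} and \eqref{eq:EW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The decomposition is the restriction of \eqref{eq:semisimple} to $U\times X^\la_\mu$, by Proposition \ref{prop:restrict}.

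Let $\la=\la_1+\dots+\la_n$ with all $\la_i$ minuscule, and let $m\colon\tilde Y\to Y_\la$ be the convolution of the $\Gr^{\la_i}$. Then $\tilde X=m^{-1}(X^\la_\mu)$ is a symplectic resolution of $X^\la_\mu$ \cite{KWWY}, and $m^{-1}(U\times X^\la_\mu)=U\times\tilde X$. The geometric Satake equivalence \cite{MV} gives
\[
m_+\omega_{\tilde Y}\cong\bigoplus_\nu\IC_\nu\otimes\Hom_\g\Big(V(\nu),\bigotimes_iV(\la_i)\Big).
\]
By (W3), \eqref{eq:main} and \eqref{eq:semisimple}, this is isomorphic to $\cM_\la$. Restricting to $U\times X^\la_\mu$ gives $M(X^\la_\mu)\cong\pi_+\omega_{\tilde X}$. Taking the direct image to a point gives the second half of \eqref{eq:ES}.
\end{proof}

\begin{rem}
For $\g=\mathfrak{sl}_2$, $\la=n$ and $\mu=n-2$, the slice is the surface $yz=x^n$, and $\HP_0$ has basis $1,x,\dots,x^{n-2}$. The dual cone is the closure of the minimal nilpotent orbit of $\mathfrak{sl}_n$. Its intersection cohomology has Poincar\'e polynomial $1+q+\dots+q^{n-2}$, as Theorem \ref{thm:A} requires.
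\end{rem}

\begin{rem}
Our proof needs $\g$ to be simply laced, in (W2), (W3) and Lemma \ref{lem:simple}. It does not compute the Poisson homology of quiver varieties of types D and E, which is the other direction of Proudfoot's conjecture for this dual pair.
\end{rem}

\section{A bound from the fixed point scheme}\label{sec:fixed}

Keep the assumptions of Theorem \ref{thm:C}, and let $H\in\C[X]$ be the moment map. The ideal of $X^T$ is generated by the brackets $\{H,f\}$. The scheme $X^T$ is supported at the vertex, since its points are images of the finitely many points of $\tilde X^T$. The map $\pi$ is semismall and $X$ has finitely many leaves \cite{Ka}. Hence $M(X)$ is holonomic \cite{ES1}.

\subsection{Deformation}
There is a graded smooth Poisson deformation $\tilde{\mathcal X}\to\mathbb A^1$ of $\tilde X$, with coordinate $z$ of positive degree, having the following properties \cite[\S2]{BPW}. Its affinization $\mathcal X$ is a flat deformation of $X$. The map $\tilde{\mathcal X}\to\mathcal X$ is projective, and is an isomorphism over $z\ne0$. All fibers of $\tilde{\mathcal X}$ have the same cohomology.

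Choose a graded embedding $\mathcal X\subset A\times\mathbb A^1$, with $A$ a vector space, and let $D=D(A)$.

\begin{lem}\label{lem:lattice}
The module $M(X)$ has a submodule $N$ such that $[M(X)]=[\pi_+\omega_{\tilde X}]+[N]$ in the Grothendieck group of holonomic modules.
\end{lem}

\begin{proof}
Define a $D[z]$-module $\mathbb M$ by \eqref{eq:cyclic}, using the ideal of $\mathcal X$ and its Hamiltonian vector fields. Then $\mathbb M/z\mathbb M=M(X)$.

Let $\mathbb P$ be the relative direct image of $\omega_{\tilde{\mathcal X}/\mathbb A^1}$. It is a complex of $D[z]$-modules with finitely generated cohomology. Its localization at $z$ lies in degree zero. So does its derived specialization at $z=0$, which is $\pi_+\omega_{\tilde X}$, by semismallness. It follows that $\mathbb P$ is a module without $z$-torsion.

Over $z\ne0$, Hamiltonian vector fields span the relative tangent bundle of $\mathcal X$, so $\mathbb M[z^{-1}]\cong\mathbb P[z^{-1}]$. The image $\mathbb M'$ of $\mathbb M$ and the module $\mathbb P$ are thus two finitely generated lattices in one $D[z^{\pm1}]$-module. The reductions of two such lattices modulo $z$ have the same class. Take $N$ to be the kernel of $M(X)\to\mathbb M'/z\mathbb M'$.
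\end{proof}

\subsection{An intersection number}
Lift $H$ and the fields $\xi_f$ to $A$. Let $Z\subset T^*A$ be the subscheme defined by $I_X$ and the symbols of the $\xi_f$. Let $\mathfrak q$ be the ideal of the graph of $dH$, which is generated by $\dim A$ elements. Then
\[
\C[Z]/\mathfrak q=\C[X^T].
\]

For a holonomic module $L$ with singular support in $Z$, choose a good filtration. Let $e(L)$ be the Euler characteristic of the Koszul complex of these generators on $\gr L$. By \cite[IV.A.3]{Se}, this is the multiplicity of $\gr L$ with respect to $\mathfrak q$. So it depends only on the characteristic cycle, it is additive, and
\[
0\le e(L)\le\dim(\gr L/\mathfrak q\gr L).
\]
Clearly $e(\delta)=1$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The generator of $M(X)$ defines a filtration for which $\gr M(X)$ is a quotient of $\C[Z]$. Hence $e(M(X))\le\dim\C[X^T]$.

By Laumon's formula for the associated graded of a proper direct image \cite{La}, $e(\pi_+\omega_{\tilde X})$ is the intersection number in $T^*\tilde X$ of the zero section with the graph of $d(H\circ\pi)$. Their scheme-theoretic intersection is $\tilde X^T$, which is reduced because $\tilde X$ is smooth. So $e(\pi_+\omega_{\tilde X})=|\tilde X^T|$.

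Lemma \ref{lem:lattice} now gives
\[
[N:\delta]\le e(N)\le\dim\C[X^T]-|\tilde X^T|.
\]
The decomposition theorem for semismall maps gives $[\pi_+\omega_{\tilde X}:\delta]=\dim H^{\dim X}(\tilde X)$. Therefore, by \eqref{eq:HP},
\[
\dim\HP_0(X)\le[M(X):\delta]\le\dim H^{\dim X}(\tilde X)+\dim\C[X^T]-|\tilde X^T|.
\]

For the lower bound, $\HP_0(\mathcal X)$ is a graded $\C[z]$-module, finitely generated because its fiber $\HP_0(X)$ at $0$ is finite dimensional. Its fiber at $1$ is $\HP_0$ of a smooth affine symplectic variety, namely its middle cohomology $H^{\dim X}(\tilde X)$. The bound follows by semicontinuity.
\end{proof}

\begin{rem}\label{rem:Hikita}
Suppose the fixed subscheme $\mathcal X^T$ is flat over $\mathbb A^1$. Then $\dim\C[X^T]=|\tilde X^T|$, and Theorem \ref{thm:C} gives $\HP_0(X)\cong H^{\dim X}(\tilde X)$. The Hikita--Nakajima conjecture identifies $\C[\mathcal X^T]$ with the equivariant cohomology of the dual resolution, and so implies this flatness. The recent preprint \cite{OAI} proves that identification for flavor deformations of the Coulomb branches of arbitrary quivers. Granting it, the second half of \eqref{eq:ES} holds for every conical quiver Coulomb branch which is resolved by a flavor cocharacter. Nothing else in this paper depends on \cite{OAI}.
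\end{rem}

\end{document}
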